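\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\htop}{h^*_{top}}

\begin{document}
\title[Realization and rigidity of ergodic measures]{Realization and rigidity of
ergodic measures in minimal group actions with finite sequence entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic action of a countable amenable group with finite
maximal sequence entropy and essentially free Kronecker factor has a strictly
ergodic model in which the topological and the measure-theoretic maximal sequence
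entropies are equal. More generally, under a freeness assumption, we determine
which families of ergodic systems form the set of ergodic measures of a minimal
system with maximal sequence entropy $\log K$. Non-amenable groups behave
differently. A minimal action of a Kazhdan group with an invariant measure and
finite maximal sequence entropy is uniquely ergodic, and is almost everywhere one
to one over its maximal equicontinuous factor. Every non-abelian free group has a
free ergodic action of maximal sequence entropy $\log2$ with no uniquely ergodic
model. In particular, the Jewett--Krieger theorem does not extend to all countable
groups.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $G$ is a countably infinite discrete group. A \textbf{$G$-system}
$(X,G)$ is an action of $G$ by homeomorphisms of a compact metric space $(X,d)$. A
\textbf{$G$-measure preserving system} $(\Omega,P,G)$ is a measure preserving
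action on a standard probability space. A \textbf{model} of $(\Omega,P,G)$ is a
$G$-system with an invariant measure $\mu$ such that $(X,\mu,G)$ is isomorphic to
$(\Omega,P,G)$. A $G$-system is \textbf{strictly ergodic} if it is minimal and has
exactly one invariant probability measure.

Sequence entropy is due to Kushnirenko \cite{Ku} in the measurable category and to
Goodman \cite{Go} in the topological one. Taking the supremum over all sequences
gives the maximal sequence entropies $h^*_P(G)$ and $\htop(X,G)$. Unlike ordinary
entropy, they are not linked by a variational principle, even on strictly ergodic
systems. Finiteness of $\htop$ is nevertheless a strong restriction on the
invariant measures of a minimal system. This was shown for $\htop=0$ in
\cite{HLSY}, and for finite values in \cite{MS,HLSY2}. Liu, Wang and Xu
\cite[Theorem 1.2]{LWX} proved that every minimal $G$-system satisfies
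\begin{equation}\label{eq-lwx}
\sum_{\mu\in\mathcal M^e(X,G)}e^{h^*_\mu(G)}\le e^{\htop(X,G)},
\end{equation}
where $\mathcal M^e(X,G)$ is the set of ergodic measures. Further restrictions
were found by Liu, Xu and Zhang \cite{LXZ} and by Liu \cite{Liu}. For amenable
groups, Liu studies the sum in which each term of \eqref{eq-lwx} is weighted by
the degree of the Kronecker factor of $\mu$ over the maximal equicontinuous factor.
He also realizes every finite multiplicity profile over an irrational rotation,
and every value $\log K$ by a uniquely ergodic subshift when $G$ is virtually
$\Z^r$.

These results give necessary conditions and particular examples. They leave open
which ergodic systems actually occur. Our first theorem says that for amenable
groups nothing is lost in passing from the measurable to the topological category:
$h^*_P(G)$ is the minimum of $\htop$ over all minimal models.

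\begin{thm}\label{thm-var}
Let $G$ be amenable and let $(\Omega,P,G)$ be an ergodic $G$-measure preserving
system with $h^*_P(G)<\infty$ whose Kronecker factor is essentially free. Then it
has a strictly ergodic model $(X,G)$ with
$$\htop(X,G)=h^*_P(G).$$
\end{thm}

This is a special case of the following classification.

\begin{thm}\label{thm-class}
Let $G$ be amenable, let $K\in\N$, and let $(\Omega_i,P_i,G)$, $1\le i\le r$, be
ergodic $G$-measure preserving systems. The following are equivalent.
\begin{itemize}
\item[(1)] There is a minimal $G$-system $(X,G)$ with $\htop(X,G)=\log K$ and
essentially free maximal equicontinuous factor, which has exactly $r$ ergodic
measures $\mu_1,\dots,\mu_r$, with $(X,\mu_i,G)\cong(\Omega_i,P_i,G)$.
\item[(2)] There is an essentially free ergodic system with discrete spectrum of
which each $(\Omega_i,P_i,G)$ is a $k_i$ to one extension, with
$k_1+\dots+k_r\le K$.
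\end{itemize}
\end{thm}

\begin{rem}\label{rem-free}
If an essentially free system is $k$ to one over a factor, then almost every
stabilizer in the factor has at most $k$ elements. So for torsion-free $G$ the
freeness conditions above hold as soon as the given systems are essentially free.
For $G=\Z$, \emph{every} ergodic system has a strictly ergodic model with
$\htop=h^*_P$. Indeed, the case $h^*_P=\infty$ follows from \eqref{eq-lwx} and the
Jewett--Krieger theorem \cite{Je,Kr}, and a finite extension of a finite system is
its own model. In general, freeness cannot be omitted from Theorem \ref{thm-var};
see Remark \ref{rem-lamp}.
\end{rem}

Furstenberg and Weiss \cite{FW} realized measurable extensions of minimal systems
by minimal almost one to one extensions, and B\'eguin, Crovisier and Le Roux
\cite{BCL} did so on manifolds with control of all invariant measures. For
sequence entropy one needs to bound \emph{every} fiber, because $\htop$ detects
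sets of measure zero. Fuhrmann, Glasner, J\"ager and Oertel \cite{FG} gave an
example of an at most two to one minimal extension of a rotation with two ergodic
measures. The next theorem does this for an arbitrary measurable cocycle. We write
$[k]=\{1,\dots,k\}$.

\begin{thm}\label{thm-real}
Let $G$ be amenable, $(Y,G)$ a zero-dimensional minimal $G$-system, $\nu$ an
essentially free ergodic measure on $Y$, and $c:G\times Y\to\mathrm{Sym}(k)$ a
Borel cocycle. Let $Y_0\subset Y$ have full measure. Then there are a
zero-dimensional minimal $G$-system $(X,G)$, a factor map $p:X\to Y$ and an
invariant Borel set $Y_1\subset Y_0$ of full measure such that
\begin{itemize}
\item[(1)] $|p^{-1}(y)|=1$ for every $y\notin Y_1$;
\item[(2)] $p^{-1}(Y_1)$ is Borel isomorphic, over $Y_1$, to the skew product
$Y_1\times_c[k]$.
\end{itemize}
\end{thm}

The inequality \eqref{eq-lwx} holds for all groups, so one may expect Theorem
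\ref{thm-class} to do so as well. It fails as badly as possible in the presence of
a spectral gap. Let $\pi:(X,G)\to(H,G)$ be the map onto the maximal equicontinuous
factor, $\nu$ the invariant measure of $H$, and $E(H)$ its Ellis group.

\begin{thm}\label{thm-rigid}
Let $(X,G)$ be a minimal $G$-system with an invariant probability measure and with
$\htop(X,G)<\infty$.
\begin{itemize}
\item[(1)] If the action of $G$ on $E(H)$ has spectral gap, then $(X,G)$ has a
unique invariant measure $\mu$, the Kronecker factor of $\mu$ is $(H,\nu,G)$, and
$$|\pi^{-1}(y)|=\min_{y'\in H}|\pi^{-1}(y')|=e^{h^*_\mu(G)}
\quad\text{for $\nu$-a.e. }y\in H.$$
\item[(2)] If $G$ has property {\rm(T)}, then $|\pi^{-1}(y)|=1$ for $\nu$-a.e.
$y\in H$.
\end{itemize}
\end{thm}

Thus for a Kazhdan group the left side of \eqref{eq-lwx} is $0$ or $1$ whenever
the right side is finite. The proof compares a fiber with its small right
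translates, an idea that comes from the cocycle superrigidity theorems of Ioana
\cite{Io} and Furman \cite{Fu}.

Finally, Theorem \ref{thm-var} fails for free groups, and for a basic reason. The
Jewett--Krieger theorem was extended to essentially free actions of amenable
groups by Weiss and Rosenthal (see \cite{We1,Ro}). Weiss \cite{We2} proved that
essentially free actions of arbitrary countable groups have minimal models.
Whether ergodic ones always have uniquely ergodic models has, as far as we know,
remained open. The answer is no.

\begin{thm}\label{thm-jk}
Let $G$ be a non-amenable group which maps onto the lamplighter group
$(\Z/2\Z)\wr\Z$. Then some essentially free ergodic $G$-measure preserving system
$(\Omega,P,G)$ has no uniquely ergodic model. If $G$ is a non-abelian free group,
it can be chosen with $h^*_P(G)=\log2$, and then $\htop\ge\log3$ in each of its
minimal models.
\end{thm}

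Section 2 collects the background. Theorem \ref{thm-real} is proved in Section 3,
Theorems \ref{thm-var} and \ref{thm-class} in Section 4, Theorem \ref{thm-rigid}
in Section 5 and Theorem \ref{thm-jk} in Section 6. An auxiliary bound on fibers
is proved in Appendix A.

\section{Preliminary}

\subsection{Equicontinuous systems and finite extensions}
Let $(H,G)$ be minimal and equicontinuous. Its Ellis semigroup $E(H)$ is a compact
metrizable group in which the image of $G$ is dense. It acts transitively on $H$,
and we give $H$ an invariant metric. For $y_0\in H$ the map $z\mapsto zy_0$ is
open and sends the Haar measure $m$ of $E(H)$ to the unique invariant measure $\nu$
of $H$; see \cite{Au}. Every ergodic system with discrete spectrum is isomorphic
to such an $(H,\nu,G)$ \cite{Ma}. The Kronecker factor of an ergodic system is its
largest factor with discrete spectrum. It is generated by the finite-dimensional
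invariant subspaces of $L^2$.

An ergodic extension of $(Y,\nu,G)$ is \textbf{$k$ to one} if almost every
conditional measure is uniform on $k$ points. By Rokhlin's skew product theorem
\cite[Theorem 3.18]{Gl}, it is then isomorphic to $Y\times_c[k]$, that is, to the
action $g(y,i)=(gy,c(g,y)i)$ for a Borel map $c:G\times Y\to\mathrm{Sym}(k)$ with
$c(hg,y)=c(h,gy)c(g,y)$ almost everywhere.

\begin{lem}\label{lem-min}
Let $p:(X,G)\to(Y,G)$ be a factor map with $Y$ minimal. If the points $x$ with
$p^{-1}(p(x))=\{x\}$ are dense in $X$, then $X$ is minimal.
\end{lem}
\begin{proof}
A nonempty closed invariant subset of $X$ maps onto $Y$, so it contains all such
points.
\end{proof}

\subsection{Sequence entropy}
Write $N(\mathcal U)$ for the least cardinality of a subcover of an open cover
$\mathcal U$. Then
$$\htop(X,G)=\sup_{\mathcal U}\sup_{(g_i)}\limsup_{n\to\infty}\frac1n
\log N\Big(\bigvee_{i=1}^ng_i^{-1}\mathcal U\Big),$$
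where $(g_i)$ runs over all sequences in $G$. This quantity does not increase
under factor maps. When $X$ is zero-dimensional, it suffices to let $\mathcal U$
run over clopen partitions. The number $h^*_P(G)$ is defined in the same way, with
finite measurable partitions and Shannon entropy. We use three results of
\cite{LWX}, valid for every $G$.

\begin{thm}[{\cite[Theorem 2.9, Lemma 4.4, Proposition 3.1]{LWX}}]\label{thm-lwx}
\leavevmode
\begin{itemize}
\item[(1)] An ergodic system has $h^*_P(G)=\log k$, $k\in\N$, if and only if it is
$k$ to one over its Kronecker factor.
\item[(2)] An invariant function on a product of two $G$-measure preserving systems
is measurable with respect to the product of their Kronecker factors.
\item[(3)] Let $K\ge2$, $\gamma\in(0,1)$ and $\epsilon>0$. Suppose that for any
nonempty open sets $U_1,\dots,U_M\subset X$ there is $g\in G$ such that at least
$(1-\gamma)M$ of the sets $gU_j$ contain $K$ points at mutual distances greater
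than $\epsilon$. Then $\htop(X,G)\ge\log((1-\gamma)K)$.
\end{itemize}
\end{thm}

\begin{lem}\label{lem-upper}
Let $p:(X,G)\to(Y,G)$ be a factor map between zero-dimensional systems, all of
whose fibers have at most $K$ points. Then $\htop(X,G)\le\htop(Y,G)+\log K$.
\end{lem}
\begin{proof}
Let $\alpha$ be a clopen partition of $X$. Each fiber meets at most $K$ atoms of
$\alpha$, and the images of the other atoms are closed. So $Y$ has a clopen
partition $\beta$ such that the preimage of each atom of $\beta$ meets at most $K$
atoms of $\alpha$. Then
$N(\bigvee_{i\le n}g_i^{-1}\alpha)\le K^nN(\bigvee_{i\le n}g_i^{-1}\beta)$.
\end{proof}

The following bound is \cite[Theorem 1.1]{LWX} for abelian groups, and it follows
from \cite{LXZ} under the local Bronstein condition. We need it without these
assumptions, so a proof is given in Appendix A.

\begin{prop}\label{prop-fiber}
Let $(X,G)$ be minimal with an invariant probability measure, and let
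$\pi:X\to H$ be the map onto its maximal equicontinuous factor. Then
$|\pi^{-1}(y)|$ is $\nu$-a.e. equal to a constant $k\le e^{\htop(X,G)}$.
\end{prop}

\subsection{Spectral gap}
A $G$-measure preserving system $(Z,m,G)$ has \textbf{spectral gap} if there are a
finite set $S\subset G$ and $\kappa>0$ such that
\begin{equation}\label{eq-gap}
\Big\|v-\int v\,dm\Big\|_2\le\kappa\sum_{s\in S}\|v\circ s-v\|_2
\qquad\text{for all }v\in L^2(m).
\end{equation}
If $G$ has property (T), there are $S$ and $\kappa$ such that, in every unitary
representation, the distance from a vector $v$ to the invariant vectors is at most
$\kappa\sum_{s\in S}\|sv-v\|$; see \cite{BHV}. In particular, every ergodic action
of $G$ then has spectral gap.

Given $S$ and a Borel set $B\subset Z$, call a Borel set $A\subset B$
\textbf{$B$-invariant} if $z\in A\Leftrightarrow sz\in A$ whenever $s\in S$ and
$z,sz\in B$.

\begin{lem}\label{lem-giant}
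Assume \eqref{eq-gap}. There is $\eta>0$ such that every Borel set $B$ with
$m(B)>1-\eta$ contains a $B$-invariant set $A$ with $m(A)>3/4$, all of whose
$B$-invariant subsets have measure $0$ or $m(A)$.
\end{lem}
\begin{proof}
If $A$ is $B$-invariant, then $m(s^{-1}A\triangle A)\le2\eta$ for $s\in S$. So
\eqref{eq-gap} gives $m(A)(1-m(A))\le2\eta\kappa^2|S|^2$. For small $\eta$, every
$B$-invariant set therefore has measure less than $1/4$ or greater than $3/4$. The
sets of the second kind include $B$ and are closed under countable intersections.
One of least measure has the required property.
\end{proof}

\section{Proof of Theorem \ref{thm-real}}

We first find a compact set $C$ of positive measure on which both the return times
and the cocycle are continuous. It plays the role of the dynamically coherent
Cantor sets of \cite{BCL}. We then label the complement of $C$ so that, close to
$C$, the labels follow one sheet of the skew product.

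After shrinking $Y_0$, we may assume that it is an invariant Borel set on which
the action is free and the cocycle identity holds everywhere. By the theorem of
Ornstein and Weiss \cite{OW}, we may also assume that the orbit relation on $Y_0$
is the union of Borel equivalence relations $E_1\subset E_2\subset\cdots$ with
finite classes. Since $\nu$ has no atoms, we may assume that $Y_0$ omits an orbit.
Then every compact subset of $Y_0$ is nowhere dense. Note also that $Y$ has no
isolated points.

A \textbf{tower} is a pair $(B,F)$, where $B\subset Y_0$ is nonempty and compact,
$F\subset G$ is a finite set containing the identity $e$, and the \textbf{levels}
$fB$, $f\in F$, are pairwise disjoint. Its \textbf{columns} are the sets $Fy$,
$y\in B$.

\begin{lem}\label{lem-towers}
There are a compact set $C\subset Y_0$ with $\nu(C)\ge1/2$ and, for each $n\in\N$,
a finite family $\cT_n$ of towers whose levels partition $C$, such that:
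\begin{itemize}
\item[(T1)] if $(B,F)\in\cT_n$ and $f\in F$, then $\operatorname{diam}(fB)<1/n$ and
$c(f,\cdot)$ takes a constant value $\sigma_{B,f}$ on $B$;
\item[(T2)] if $(B,F)\in\cT_{n+1}$ and $f\in F$, then there are $(B',F')\in\cT_n$
and $f'\in F'$ with $fB\subset f'B'$ and $F'f'^{-1}f\subset F$;
\item[(T3)] if $y,gy\in C$, then $y$ and $gy$ lie in the same column of $\cT_n$ for
all large $n$.
\end{itemize}
\end{lem}
\begin{proof}
Enumerate $G=\{g_1,g_2,\dots\}$. We construct integers $m_1<m_2<\cdots$ and compact
sets $C_1\supset C_2\supset\cdots$. Each $C_n$ will be partitioned into the levels
of finitely many towers, whose columns are the classes of $E_{m_n}$ restricted to
$C_n$. Start with $m_0=0$ and $C_0=Y_0$, whose columns are single points.

Suppose that stage $n-1$ is complete. For $l>m_{n-1}$, let $D_l$ be the union of
those columns of $C_{n-1}$ in which every point $y$ satisfies $(y,g_jy)\in E_l$ for
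all $j\le n$. Columns are finite, so $D_l$ increases to $C_{n-1}$. Choose $m_n$ such
that $D=D_{m_n}$ satisfies $\nu(C_{n-1}\setminus D)<2^{-n-2}$. Each class of
$E_{m_n}|_D$ is a union of columns of $C_{n-1}$.

Take a Borel transversal of $E_{m_n}|_D$. Split it into countably many Borel sets
$B$ with the following properties. The class of $y\in B$ is $Fy$, where $F$ depends
only on $B$. For $f\in F$, the map $c(f,\cdot)$ is constant on $B$, the set $fB$
has diameter less than $1/n$, and, if $n\ge2$, it lies in one level of stage $n-1$.
Keep finitely many of the sets $B$ and replace each by a compact subset, in such a
way that the union $C_n$ of the resulting levels satisfies
$\nu(D\setminus C_n)<2^{-n-2}$. This completes stage $n$.

Put $C=\bigcap_nC_n$. Then $\nu(C)\ge1/2$, and $C$ is a union of columns of every
stage. Let $\cT_n$ consist of the towers $(B\cap C,F)$ of stage $n$ with
$B\cap C\ne\emptyset$. Property (T1) is clear, and (T3) follows from the definition
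of $D$. For (T2), let $f'B'$ be the level of stage $n$ containing $fB$, and let
$y\in B$. The column of stage $n$ through $fy$ is $F'f'^{-1}fy$, and it is contained
in $Fy$. Since the action on $Y_0$ is free, $F'f'^{-1}f\subset F$.
\end{proof}

\begin{lem}\label{lem-label}
There is a locally constant map $W:Y\setminus C\to[k]$ such that:
\begin{itemize}
\item[(a)] if $y,gy\in C$, then every $y'$ close enough to $y$ satisfies either
$$y',gy'\in C\ \text{ and }\ c(g,y')=c(g,y),$$
or
$$y',gy'\notin C\ \text{ and }\ W(gy')=c(g,y)W(y');$$
\item[(b)] $W$ takes all $k$ values in every neighborhood of every point of $C$.
\end{itemize}
\end{lem}
\begin{proof}
By induction on $n$, we choose for each $(B,F)\in\cT_n$ a clopen set
$V_B\supset B$. We require that the sets $fV_B$, for $(B,F)\in\cT_n$ and $f\in F$,
be pairwise disjoint and of diameter less than $1/n$. Let $U_n$ be their union. At
stage $n+1$ we require in addition that $fV_B\subset f'V_{B'}$ in the situation of
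(T2), and that $V_{B'}\not\subset U_{n+1}$ for every $(B',F')\in\cT_n$. All
sufficiently small clopen neighborhoods satisfy these conditions. For the last one,
note that $V_{B'}$ contains a point outside the nowhere dense set $C$.

The sets $U_n$ decrease to $C$, and $fV_B\cap C=fB$. Call the sets $Fv$, for
$(B,F)\in\cT_n$ and $v\in V_B$, the \emph{$n$-columns}. They partition $U_n$. By
(T2), the $n$-column through a point $fv$ of an $(n+1)$-column $Fv$ is
$F'f'^{-1}fv\subset Fv$. So every $(n+1)$-column is a union of $n$-columns, and so
is $U_n\setminus U_{n+1}$.

For $(B,F)\in\cT_n$ the set $V_B\setminus U_{n+1}$ is nonempty and clopen. Choose a
locally constant surjection $w_B:V_B\setminus U_{n+1}\to[k]$ and put
$$W(fv)=\sigma_{B,f}\,w_B(v)\qquad(f\in F,\ v\in V_B\setminus U_{n+1}).$$
Put $W=1$ outside $U_1$. This defines a locally constant map on $Y\setminus C$. It
takes all values on each $fV_B\setminus C$, which gives (b).

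We claim that for every $n$ and every $(B,F)\in\cT_n$,
\begin{equation}\label{eq-equiv}
W(fv)=\sigma_{B,f}W(v)\qquad(f\in F,\ v\in V_B\setminus C).
\end{equation}
An $n$-column outside $C$ lies in an $l$-column contained in $U_l\setminus U_{l+1}$
for some $l\ge n$, and on that $l$-column \eqref{eq-equiv} holds by definition. So
it suffices to show that \eqref{eq-equiv} passes from an $(n+1)$-column $Fv$ to an
$n$-column $F'v'\subset Fv$. Here $v'=bv$ with $b=f'^{-1}f\in F$ as in (T2), and
$bB\subset B'$. For $f''\in F'$, the cocycle identity at a point of $B$ gives
$\sigma_{B,f''b}=\sigma_{B',f''}\sigma_{B,b}$. Hence
$$W(f''v')=\sigma_{B,f''b}W(v)=\sigma_{B',f''}W(v'),$$
which proves the claim.

Now let $y,gy\in C$. By (T3), there are a tower $(B,F)$, a point $y_1\in B$ and
$f_1,f_2\in F$ with $y=f_1y_1$ and $gy=f_2y_1$. By freeness $g=f_2f_1^{-1}$. On
$f_1B$ we have $c(g,\cdot)=\sigma_{B,f_2}\sigma_{B,f_1}^{-1}$. Together with
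\eqref{eq-equiv}, this shows that (a) holds for all $y'\in f_1V_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-real}]
Let $G$ act on $Y\times[k]^G$ by $h(y,x)=(hy,hx)$, where $(hx)(g)=x(gh)$. Let $X$ be
the set of pairs $(y,x)$ such that, for all $g,h\in G$,
\begin{align}
x(g)&=W(gy)&&\text{if }gy\notin C,\label{eq-X1}\\
x(hg)&=c(h,gy)x(g)&&\text{if }gy\in C\text{ and }hgy\in C.\label{eq-X2}
\end{align}
This set is invariant. To see that it is closed, let $(y_j,x_j)\in X$ tend to
$(y,x)$. Condition \eqref{eq-X1} passes to the limit because $W$ is locally constant
on an open set. If $gy,hgy\in C$, then both alternatives of Lemma
\ref{lem-label}(a) give $x_j(hg)=c(h,gy)x_j(g)$ for large $j$. So \eqref{eq-X2}
passes to the limit too.

Let $p(y,x)=y$ and $Y_1=GC\subset Y_0$. By ergodicity, $\nu(Y_1)=1$. If
$y\notin Y_1$, then \eqref{eq-X1} determines $x$, which proves (1). For $y\in Y_1$
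and $i\in[k]$ put
$$x_{y,i}(g)=\begin{cases}c(g,y)i&\text{if }gy\in C,\\ W(gy)&\text{if }gy\notin C.
\end{cases}$$
By the cocycle identity, $(y,i)\mapsto(y,x_{y,i})$ is an equivariant Borel bijection
from $Y_1\times_c[k]$ onto $p^{-1}(Y_1)$. This proves (2).

It remains to prove minimality. Let $(y,x)\in X$ with $y\in C$. The set $Y_1$ is
meager, so Lemma \ref{lem-label}(b) provides points $y_j\notin Y_1$ with $y_j\to y$
and $W(y_j)=x(e)$. Any limit point $(y,x')$ of their lifts has $x'(e)=x(e)$, and
hence $x'=x$ by \eqref{eq-X1} and \eqref{eq-X2}. By invariance,
$p^{-1}(Y\setminus Y_1)$ is dense in $X$. Lemma \ref{lem-min} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-var} and Theorem \ref{thm-class}}

Theorem \ref{thm-real} needs a zero-dimensional base. We first show that an
equicontinuous system can be made zero-dimensional without creating sequence
entropy, and then that sequence entropy can be added along a single orbit. Neither
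step uses amenability.

\begin{lem}\label{lem-null}
Every minimal equicontinuous system $(H,G)$ has a zero-dimensional strictly ergodic
extension $(Y,G)$ which is one to one over $\nu$-a.e. point and satisfies
$\htop(Y,G)=0$.
\end{lem}
\begin{proof}
By the Peter--Weyl theorem, there are continuous functions $u_j:H\to\R$, $j\in\N$,
which separate points and are such that the translates of each $u_j$ span a space
of finite dimension $D_j$. Choose a countable dense set $T_j\subset\R$ with
$\nu(u_j=t)=0$ for all $t\in T_j$. Let $H_0$ be the set of $y$ with $u_j(gy)\ne t$
for all $j$, all $t\in T_j$ and all $g\in G$. It is invariant and has full measure,
so it is dense. For $y\in H_0$ let
$$\omega(y)=\big(1_{\{u_j(gy)>t\}}\big)_{j,t,g},$$
and let $Y$ be the closure of $\{(y,\omega(y)):y\in H_0\}$, with the natural action.
The fibers of $Y\to H$ over $H_0$ are single points. So $Y$ is uniquely ergodic, and
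it is minimal by Lemma \ref{lem-min}. If $(y,\omega)\in Y$, then $\omega$ determines
every $u_j(y)$, and hence $y$. Thus $Y$ is zero-dimensional, and each of its clopen
partitions depends on finitely many coordinates of $\omega$.

Fix one coordinate $(j,t,g)$ and elements $g_1,\dots,g_n$. The functions
$u_j(gg_iy)-t$ are affine functions of a single vector in $\R^{D_j}$ that depends on
$y$. Since $n$ hyperplanes cut $\R^{D_j}$ into at most $(n+1)^{D_j}$ open cells,
these functions have at most $(n+1)^{D_j}$ sign patterns on $H_0$. Therefore
$N(\bigvee_{i\le n}g_i^{-1}\alpha)$ is bounded by a polynomial in $n$ for every
clopen partition $\alpha$.
\end{proof}

\begin{lem}\label{lem-blow}
Let $(Y,G)$ be zero-dimensional and minimal, let $y_*\in Y$ have trivial
stabilizer, and let $K\in\N$. There is a zero-dimensional minimal extension
$(Y',G)$ with $\htop(Y',G)\ge\log K$, whose fibers have $K$ points over $Gy_*$ and
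one point elsewhere.
\end{lem}
\begin{proof}
Partition $Y\setminus\{y_*\}$ into nonempty clopen sets $A_1,A_2,\dots$ converging to
$y_*$. By minimality, for each $n$ there are a nonempty clopen set $V$ and
$g_{n,1},\dots,g_{n,n}\in G$ such that the sets $g_{n,i}V$ are disjoint subsets of
$A_n$. Partition $V$ into nonempty clopen sets $V_w$, $w\in[K]^n$. Put $W=w_i$ on
$g_{n,i}V_w$, and $W=1$ on the rest of $A_n$. Let
$$Y'=\{(y,x)\in Y\times[K]^G:\ x(g)=W(gy)\text{ whenever }gy\ne y_*\}.$$
This is a closed invariant set with the stated fibers. Since $W$ takes all values
near $y_*$, the points lying over $Y\setminus Gy_*$ are dense, so $Y'$ is minimal by
Lemma \ref{lem-min}. If $\alpha$ is the partition according to $x(e)$, then
$\bigvee_{i\le n}g_{n,i}^{-1}\alpha$ has $K^n$ nonempty atoms. Concatenating the
blocks $(g_{n,i})_{i\le n}$ for rapidly increasing $n$ gives a sequence along which
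$\alpha$ has entropy $\log K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
(1)$\Rightarrow$(2). By Proposition \ref{prop-fiber}, almost every fiber of
$\pi:X\to H$ has at most $K$ points. Each $\mu_i$ projects to $\nu$ and is ergodic,
so it is $k_i$ to one over $(H,\nu,G)$ for some $k_i$. The $\mu_i$ are mutually
singular, so their conditional measures have disjoint sets of atoms in almost every
fiber. Hence $k_1+\dots+k_r\le K$.

(2)$\Rightarrow$(1). Represent the common factor by a minimal equicontinuous system
$(H',G)$. Let $Y\to H'$ be given by Lemma \ref{lem-null}. Choose $y_*\in Y$ with
trivial stabilizer, and let $Y'\to Y$ be given by Lemma \ref{lem-blow}. The orbit
$Gy_*$ is a null set. So $Y'$ has a unique invariant measure $\nu'$, and
$(Y',\nu',G)$ is isomorphic to the common factor.

Put $k=k_1+\dots+k_r$. Writing each $\Omega_i$ as a skew product and taking their
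disjoint union, we obtain a Borel cocycle $c:G\times Y'\to\mathrm{Sym}(k)$ such that
the ergodic components of $Y'\times_c[k]$ are the systems $(\Omega_i,P_i,G)$. Apply
Theorem \ref{thm-real} to $Y'$ and $c$, taking for $Y_0$ the set of points that do
not lie over $Gy_*$. Let $X$ be the resulting minimal system.

Every invariant measure on $X$ projects to $\nu'$. It therefore corresponds to an
invariant measure on $Y'\times_c[k]$ that is absolutely continuous with respect to
the product of $\nu'$ and counting measure. So the ergodic measures of $X$ are
exactly the $r$ given components.

The fibers of $X\to Y$ have $K$ points over $Gy_*$, and $1$ or $k\le K$ points
elsewhere. By Lemmas \ref{lem-upper} and \ref{lem-null}, $\htop(X,G)\le\log K$. On
the other hand, $\htop(X,G)\ge\htop(Y',G)\ge\log K$. Finally, the maximal
equicontinuous factor of $X$ extends $H'$, so it is essentially free.
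\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-var}]
By Theorem \ref{thm-lwx}(1), the system is $k$ to one over its Kronecker factor,
where $h^*_P(G)=\log k$. Apply Theorem \ref{thm-class} with $r=1$ and $K=k$.
\end{proof}

\section{Proof of Theorem \ref{thm-rigid}}

By Proposition \ref{prop-fiber}, there is $k\in\N$ such that $|\pi^{-1}(y)|=k$ for
$\nu$-a.e. $y$. Let $\mu_y$ be the uniform measure on such a fiber, and put
$\mu=\int\mu_y\,d\nu(y)$. This measure is invariant, so it has full support. Every
invariant measure on $X$ projects to $\nu$, and hence is absolutely continuous with
respect to $\mu$. Property (T) implies the hypothesis of part (1), so in the whole
section we assume that \eqref{eq-gap} holds for $Z=E(H)$ with its Haar measure $m$.

\begin{lem}\label{lem-cont}
Every fiber of $\pi$ has at least $k$ points. Moreover, let $\rho$ be a unitary
representation of $G$ on $\mathbb C^n$, and let $u:X\to\mathbb C^n$ be a Borel map
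with $u(gx)=\rho(g)u(x)$ for all $g$ and $\mu$-a.e. $x$. Then $u$ agrees $\mu$-a.e.
with a continuous map.
\end{lem}
\begin{proof}
We prove both statements together; for the first one may take $u=0$. After setting
$u=0$ on an invariant null set, we may assume that it is equivariant everywhere.
Fix $y_0\in H$ and put $F(z)=\pi^{-1}(zy_0)$ for $z\in Z$, so that $gF(z)=F(gz)$. On
an invariant Borel set $Z_0$ of full measure we can write
$F(z)=\{x_1(z),\dots,x_k(z)\}$, with Borel maps $x_i$ taking distinct values.

Let $\eta$ be given by Lemma \ref{lem-giant}. By Lusin's theorem, there is a compact
set $B\subset Z_0$ with $m(B)>1-\eta$ on which all $x_i$ and $u\circ x_i$ are
continuous. Let $A\subset B$ be given by Lemma \ref{lem-giant}. Choose $r>0$ such
that the points of $F(z)$ are at least $4r$ apart for every $z\in B$. Choose
$\delta\in(0,r)$ such that $d(x,x')<\delta$ implies $d(sx,sx')<r$ for all $s\in S$.

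Fix $\epsilon>0$. There is an open neighborhood $V$ of the identity in $Z$ such
that, for all $t\in V$ and $z\in B$:
\begin{itemize}
\item[(i)] every point of $F(zt)$ is at distance less than $\delta$ from $F(z)$;
\item[(ii)] if $zt\in B$, then $d(x_i(zt),x_i(z))<\delta$ and
$|u(x_i(zt))-u(x_i(z))|<\epsilon$ for all $i$.
\end{itemize}
Indeed, (ii) is uniform continuity on $B$. If (i) failed for all $V$, there would be
$z_j\to z$ in $B$, $t_j\to e$, and points of $F(z_jt_j)$ at distance at least
$\delta$ from $F(z_j)$. A limit of these points lies in $F(z)$, which contradicts
$F(z_j)\to F(z)$.

For $z\in B$ and $t\in V$, let $\theta_{z,t}:F(zt)\to F(z)$ be the nearest point map.
Suppose that $s\in S$ and $z,sz\in B$. For $x\in F(zt)$, both $\theta_{sz,t}(sx)$
and $s\theta_{z,t}(x)$ are points of $F(sz)$ within distance $r$ of $sx$. Hence
\begin{equation}\label{eq-theta}
\theta_{sz,t}(sx)=s\theta_{z,t}(x).
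\end{equation}
Call $z\in B$ \emph{$t$-good} if $zt\in Z_0$, the map $\theta_{z,t}$ is a bijection,
and $|u(x)-u(\theta_{z,t}x)|<\epsilon$ for all $x\in F(zt)$. This is a Borel
condition on $(z,t)$. By \eqref{eq-theta} and the unitarity of $\rho$, the set of
$t$-good points is $B$-invariant. By (ii) it contains $A\cap Bt^{-1}$, which has
positive measure. So for every $t\in V$, almost every $z\in A$ is $t$-good. By
Fubini's theorem we can fix $z\in A$ which is $t$-good for almost every $t\in V$.

For these $t$, the set $F(zt)$ contains $k$ points at mutual distances at least
$2r$. This is a closed condition on $t$, so it holds for all $t\in V$. Thus all
fibers over the open set $zVy_0$ have at least $k$ points, and by minimality so do
all fibers.

Next consider the nonempty open set
$$O=\{x\in\pi^{-1}(zVy_0):\ d(x,x_1(z))<\delta\}.$$
The image of $m|_V$ under $t\mapsto zty_0$ is equivalent to the restriction of $\nu$
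to $zVy_0$. Therefore $|u(x)-u(x_1(z))|<\epsilon$ for $\mu$-a.e. $x\in O$. The
translates of $O$ cover $X$, and $\rho$ is unitary. So every point has a
neighborhood on which the essential oscillation of $u$ is at most $2\epsilon$. Since
$\epsilon$ is arbitrary and $\mu$ has full support, $u$ agrees almost everywhere with
a continuous map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
(1) Take $\rho$ trivial in Lemma \ref{lem-cont}. Invariant functions are then
continuous, and so constant by minimality. Hence $\mu$ is ergodic, and it is the
only invariant measure. An orthonormal basis of a finite-dimensional invariant
subspace of $L^2(\mu)$ gives a map $u$ as in Lemma \ref{lem-cont}. Its continuous
version maps $X$ onto an equicontinuous system, so it factors through $\pi$. Thus
$H$ is the Kronecker factor of $\mu$. The displayed equalities follow from Lemma
\ref{lem-cont} and Theorem \ref{thm-lwx}(1).

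(2) For $\tau>0$, let $\nu_\tau$ be $\nu\times\nu$ conditioned on the invariant set
of pairs at distance less than $\tau$. Both of its marginals equal $\nu$, because
all balls of radius $\tau$ have the same measure. Let $\nu_0$ be the diagonal
measure. For $\tau\ge0$ put
$$\lambda_\tau=\int\mu_y\times\mu_{y'}\,d\nu_\tau(y,y'),$$
and let $\mathbb E_\tau$ be the conditional expectation on $H\times H$ in
$L^2(\lambda_\tau)$. For $\tau>0$, the measure $\lambda_\tau$ is the normalized
restriction of $\mu\times\mu$ to an invariant set. By part (1) and Theorem
\ref{thm-lwx}(2), its invariant functions are $H\times H$-measurable. So property
(T) gives $S$ and $\kappa$, independent of $\tau>0$, such that
\begin{equation}\label{eq-T}
\|\xi-\mathbb E_\tau\xi\|_{L^2(\lambda_\tau)}\le
\kappa\sum_{s\in S}\|\xi\circ s-\xi\|_{L^2(\lambda_\tau)}.
\end{equation}
Let $\xi$ be continuous on $X\times X$. The square of each norm in \eqref{eq-T} has
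the form $\int\Phi(\mu_y,\mu_{y'})\,d\nu_\tau$ with $\Phi$ weak$^*$ continuous. By
Lusin's theorem applied to $y\mapsto\mu_y$, such an integral tends to
$\int\Phi(\mu_y,\mu_y)\,d\nu$ as $\tau\to0$. So \eqref{eq-T} holds for $\tau=0$ and
continuous $\xi$, and by density for all $\xi\in L^2(\lambda_0)$. Take for $\xi$ the
indicator function of the diagonal of $X\times X$. It is invariant, and
$\mathbb E_0\xi=1/k$. Hence $\xi=1/k$ almost everywhere, which forces $k=1$.
\end{proof}

\section{Proof of Theorem \ref{thm-jk}}

We build a system containing small, almost invariant sets on which a spectral
inequality holds, although this inequality fails on the whole space. In any model,
these sets produce a second invariant measure.

Let $L=(\Z/2\Z)\wr\Z$. It is generated by elements $a$ and $b$, subject to the
relations that the conjugates $b^jab^{-j}$ are commuting involutions. Fix an
irrational $\alpha$ and a closed nowhere dense set $E\subset\T$ of positive Lebesgue
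measure. Then $L$ acts on $\T\times\{\pm1\}$, preserving Haar measure, by
$$b(t,\varepsilon)=(t+\alpha,\varepsilon),\qquad
a(t,\varepsilon)=\begin{cases}(t,-\varepsilon)&\text{if }t\in E,\\
(t,\varepsilon)&\text{if }t\notin E.\end{cases}$$
This action is ergodic: an invariant function does not depend on $t$ because of $b$,
and then it does not depend on $\varepsilon$ because of $a$.

\begin{proof}[Proof of Theorem \ref{thm-jk}]
Let $N$ be the kernel of a surjection $G\to L$, and let $\tilde a\in G$ map to $a$.
Choose an essentially free $G$-measure preserving system $(\Omega_0,P_0,G)$ which
satisfies \eqref{eq-gap} for some finite set $S\subset N$. The Bernoulli shift on
$[0,1]^G$ will do. Indeed, $N$ is non-amenable because $L$ is amenable, and $N$ acts
on the functions of mean zero by a subrepresentation of a multiple of its regular
representation.

Let $\Omega=\Omega_0\times\T\times\{\pm1\}$, with the product measure $P$ and the
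diagonal action. This action is essentially free. It is ergodic, because an
$N$-invariant function depends only on $(t,\varepsilon)$.

Since $E$ is closed and nowhere dense, for each $n$ there is an interval $I_n$ such
that the intervals $I_n+j\alpha$, $0\le j<n$, are pairwise disjoint and do not meet
$E$. Let $J_n$ be their union, and let $P_n$ be the normalized restriction of $P$ to
$\Omega_0\times J_n\times\{\pm1\}$. The set $J_n\times\{\pm1\}$ is invariant under
$a$, and $b$ moves a proportion at most $1/n$ of it outside itself. Hence
$\|gP_n-P_n\|\to0$ in total variation for every $g\in G$.

On $\Omega_0\times J_n\times\{\pm1\}$, the element $\tilde a$ and the elements of $S$
move only the first coordinate. Applying \eqref{eq-gap} for each fixed
$(t,\varepsilon)$ and integrating, we find that
\begin{equation}\label{eq-obst}
\|v\circ\tilde a-v\|_2\le2\kappa\sum_{s\in S}\|v\circ s-v\|_2
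\end{equation}
for all $v\in L^2(P_n)$. But \eqref{eq-obst} fails in $L^2(P)$. The nonzero function
$v=\varepsilon1_E(t)$ is $N$-invariant and satisfies $v\circ\tilde a=-v$.

Now let $(X,G)$ with the measure $\mu$ be any model of $(\Omega,P,G)$. Since
$P_n\ll P$, the isomorphism carries $P_n$ to a probability measure $\mu_n$ on $X$.
Let $\mu'$ be a weak$^*$ limit point of $(\mu_n)$. It is invariant. For continuous
$v$, the inequality \eqref{eq-obst} holds in every $L^2(\mu_n)$, and hence in
$L^2(\mu')$. By density it holds for all $v\in L^2(\mu')$. As it fails in
$L^2(\mu)$, we have $\mu'\ne\mu$. So $(X,G)$ is not uniquely ergodic.

Finally, let $G$ be free of rank at least two. Map two basis elements
$\tilde a,\tilde b$ to $a,b$, and the others to the identity. Embed $G$ in
$\mathrm{SU}(2)$ by matrices with algebraic entries, and take
$\Omega_0=\mathrm{SU}(2)$ with the action by left translations. The set
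$S=\{\tilde a^2,\tilde b\tilde a^2\tilde b^{-1}\}$ lies in $N$ and freely generates a
free group. Bourgain and Gamburd \cite{BG} proved that \eqref{eq-gap} holds on
$\mathrm{SU}(2)$ for any two free generators with algebraic entries. So the argument
above applies.

The system $\Omega$ is now two to one over $\mathrm{SU}(2)\times\T$, which has
discrete spectrum. It does not itself have discrete spectrum, since it would then
have a strictly ergodic equicontinuous model. By Theorem \ref{thm-lwx}(1),
$h^*_P(G)=\log2$. A minimal model has at least one further ergodic measure, so
\eqref{eq-lwx} gives $\htop\ge\log3$.
\end{proof}

\begin{rem}\label{rem-lamp}
The same proof works for the amenable group $G=L$, with $\Omega_0$ a point and
$S=\emptyset$. Thus the action of $L$ on $\T\times\{\pm1\}$, which is not essentially
free, has maximal sequence entropy $\log2$ and no uniquely ergodic model.
\end{rem}

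\appendix
\section{Proof of Proposition \ref{prop-fiber}}

Let $\mu$ be an invariant measure on $X$. It has full support. Let
$\mu=\int\mu_y\,d\nu(y)$ be its disintegration over $H$, and put $Z=E(H)$. The
following lemma adapts an argument of McMahon \cite{Mc}.

\begin{lem}\label{lem-mc}
Let $n\ge2$ and let $O\subset X^n$ be open and invariant under the diagonal action.
Then $O$ agrees $\mu^n$-a.e. with the preimage of a Borel set $O'\subset H^n$, and
$\nu^n(zO'\triangle O')=0$ for every $z\in Z$.
\end{lem}
\begin{proof}
Let $O_x\subset X^{n-1}$ be the section of $O$ at the first coordinate $x$. A compact
subset of $O_x$ lies in $O_{x'}$ for all $x'$ near $x$. So $x\mapsto\mu^{n-1}(O_x)$
is lower semicontinuous. It is also invariant, and hence constant by minimality.
These two facts show that $x\mapsto1_{O_x}$ is continuous from $X$ to
$L^2(\mu^{n-1})$. This map is equivariant for an isometric action, so it depends only
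on $\pi(x)$.

Thus $1_O$ is fixed by the conditional expectation on $H$ in the first coordinate.
The same holds for every coordinate, which gives $O'$. The function $1_{O'}$ is
$G$-invariant in $L^2(\nu^n)$, and therefore $Z$-invariant by continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fiber}]
The cardinality of the fibers is almost everywhere constant by ergodicity. Suppose
that it is at least $K$, where $2\le K<\infty$, and fix $\gamma\in(0,1)$. Choose
$\epsilon>0$ such that $\nu(H_\epsilon)>1-\gamma$, where $H_\epsilon$ is the closed
set of $y$ whose fiber contains $K$ points at mutual distances at least $3\epsilon$.
We verify the hypothesis of Theorem \ref{thm-lwx}(3).

Let $U_1,\dots,U_M$ be nonempty open sets. The sets $A_j=\{y:\mu_y(U_j)>0\}$ have
positive measure. Put $n=KM$ and
$$O=\bigcup_{g\in G}g\,(U_1^K\times\dots\times U_M^K),\qquad
A=A_1^K\times\dots\times A_M^K.$$
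Let $O'$ be given by Lemma \ref{lem-mc}. Over each point of $A$ the set $O$ has
positive conditional measure, so $A\subset O'$ up to a null set.

By Fubini's theorem, there are $y_1,\dots,y_M\in H$ with
\begin{equation}\label{eq-pos}
m\{z\in Z:\ zy_j\in A_j\text{ for all }j\}>0.
\end{equation}
This property is unchanged if all $y_j$ are moved by the same element of $Z$.
Averaging over that element, we may assume that $y_j\in H_\epsilon$ for at least
$(1-\gamma)M$ indices $j$.

Let $\mathbf y\in H^n$ be the point in which each $y_j$ is repeated $K$ times. For
each $j$, the indicator function of $\{z:zy\in A_j\}$ depends continuously on $y$ in
$L^1(m)$, because orbit maps are open and right translation is continuous in
$L^1(m)$. By \eqref{eq-pos}, there is an open neighborhood $Q$ of $\mathbf y$ such
that $m\{z:z\mathbf y'\in A\}>0$ for every $\mathbf y'\in Q$. For each $z$ we have
$z^{-1}A\subset O'$ up to a null set. By Fubini's theorem, almost every point of $Q$
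therefore lies in $O'$. Since $\mu^n$ has full support, the preimage of $Q$ in $X^n$
is contained in the closure of $O$.

Choose a point of $X^n$ over $\mathbf y$ whose $j$-th block of $K$ coordinates is
$3\epsilon$-separated whenever $y_j\in H_\epsilon$. Approximating it by a point of
$O$, we find $g\in G$ such that, for all these $j$, the set $gU_j$ contains $K$
points at mutual distances greater than $\epsilon$. Theorem \ref{thm-lwx}(3) gives
$\htop(X,G)\ge\log((1-\gamma)K)$. Letting $\gamma\to0$ completes the proof.
\end{proof}

\end{document}
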